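# Nilpotent covers of surfaces and the homology of the Johnson filtration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minahan and Putman proved that, in genus $g\ge4$, the first homology of the Torelli group with coefficients in the rational homology of the universal abelian cover is finite-dimensional and algebraic. We prove integral finite generation and rational algebraicity in every degree $k\le g-2$. For $k\le g-3$, we prove integral finite generation for every universal nilpotent cover and every term of the Johnson filtration, with no dependence of the range on the nilpotency class or on the depth. In the same range, every term of the Johnson filtration has finitely generated homology with constant coefficients.

## 1. Introduction

Let $S=\Sigma_g^1$ be an oriented genus $g$ surface with one boundary component. Put $\pi=\pi_1(S)$, based on $\partial S$, and $H=H_1(S;\mathbb Z)$. Write $\mathrm{Mod}=\mathrm{Mod}_g^1$ for the mapping class group, $\mathcal I=\mathcal I_g^1$ for the Torelli group, and $\mathrm{Sp}=\mathrm{Sp}_{2g}(\mathbb Z)$. Lower central series are denoted $\gamma_1\supset\gamma_2\supset\cdots$. For $c\ge1$, let
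$$\mathcal C_c=H_1(\gamma_{c+1}\pi;\mathbb Z).$$
This is the first homology of the universal nilpotent cover of class $c$. It is a $\mathrm{Mod}$-module of infinite rank.

### Previous results

* Minahan and Putman [MP] proved that for $g\ge4$ the spaces $H_1(\mathrm{Mod};\mathcal C_1\otimes\mathbb Q)$ and $H_1(\mathcal I;\mathcal C_1\otimes\mathbb Q)$ are finite-dimensional, and that the second is an algebraic representation of $\mathrm{Sp}$. They showed that the analogous spaces for a punctured surface are infinite-dimensional.
* Gaifullin [G1] proved that $H_k(\mathcal I;\mathbb Z)$ is finitely generated and rationally algebraic for $k\le g-2$. In [G2] he proved finite generation for $(g,k)=(3,2)$. These results concern constant coefficients and at most one puncture or boundary component.
* For deeper subgroups, the finiteness results I know concern degree one. After work of Dimca–Papadima [DP] and Ershov–He [EH], Church–Ershov–Putman [CEP] proved that $\gamma_2\mathcal I$ is finitely generated for $g\geq 4$, and that $\gamma_r\mathcal I$ is finitely generated once $g$ exceeds a linear function of $r$. In genus $3$, the abelianizations of the Johnson kernel and of $\gamma_2\mathcal I$ are finitely generated, by Gaifullin and Pshenichnyi respectively; see [Ps].

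### New results

**Theorem A.** *Let $k\geq0$, $g\ge k+3$ and $c\ge1$. Let $L\le\mathrm{Mod}$ contain some term of the lower central series of $\mathcal I$, and suppose its image in $\mathrm{Sp}$ is of type $FP_\infty$. Then*
$$H_k(L;\mathcal C_c)\qquad\text{and}\qquad H_k(L;\mathbb Z)$$
*are finitely generated abelian groups. The assertion about $H_k(L;\mathbb Z)$ also holds for closed and once-punctured surfaces.*

For example, $L$ may be $\mathrm{Mod}$, $\mathcal I$, the Johnson kernel, or any term of the Johnson filtration. For the coefficients studied in [MP], we gain one more degree.

**Theorem B.** *Let $k\geq0$ and $g\ge k+2$. Then $H_k(\mathcal I;\mathcal C_1)$ and $H_k(\mathrm{Mod};\mathcal C_1)$ are finitely generated abelian groups, and $H_k(\mathcal I;\mathcal C_1\otimes\mathbb Q)$ is an algebraic representation of $\mathrm{Sp}$.*

*For $k=1$ the bound $g\ge3$ is optimal: $H_1(\mathcal I;\mathcal C_1\otimes\mathbb Q)$ is infinite-dimensional for $g=1,2$.*

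Let $\mathcal I_{g,1}\le\mathrm{Mod}_{g,1}$ be the groups of the once-punctured surface, and put $\overline{\mathcal C}=H_1(\gamma_2\pi_1(\Sigma_g);\mathbb Z)$.

**Corollary C.** *For $g\ge2$ there is a natural map*
$$H_k(\mathcal I_{g,1};\overline{\mathcal C})\longrightarrow H_{k-1}(\mathcal I_{g,1};\mathbb Z)\otimes\mathbb Z[H]$$
*whose kernel is finitely generated for $k\le g-2$ and whose cokernel is finitely generated for $k\le g-1$. The groups $H_1(\mathcal I_{g,1};\overline{\mathcal C})$ and $H_1(\mathrm{Mod}_{g,1};\overline{\mathcal C})$ have infinite rank for all $g\ge2$.*

The argument that makes Theorem A independent of the depth also has a nonabelian form.

**Theorem D.** *If $\Lambda$ is a group and $\gamma_2\Lambda$ is finitely generated, then $\gamma_r\Lambda$ is finitely generated for all $r\ge2$. In particular, for $g\ge4$ every term of the lower central series of $\mathcal I$, and of the Johnson filtration, is finitely generated.*

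I do not claim algebraicity for $c\ge2$, or that the ranges are optimal in higher degrees.

### Method

Section 4 extends Gaifullin's method [G1], which combines the complex of homologous curves with bounded generation, to prove finite generation over a nilpotent group ring. Section 6 proves vanishing of Novikov homology. The use of $\Sigma$-invariants together with Zariski density follows [EH, CEP], and the link between these invariants and Novikov homology goes back to Sikorav. The main new ingredients are a relative acyclicity statement (Proposition 3.2), the vanishing theorem (Proposition 6.3), and an averaging argument (Lemma 7.1).

## 2. Results used

Homology has integer coefficients unless others are shown. For a simplicial complex $Z$, let $\nu(Z)$ be the least $i$ with $\widetilde H_i(Z)\ne0$, or $\infty$ if there is none. Thus $\nu(\emptyset)=-1$, and $\nu(Z*Z')\ge\nu(Z)+\nu(Z')+1$.

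**(F1)** The groups $\mathrm{Mod}$ and $\mathrm{Sp}$ are of type $FP_\infty$, as are finitely generated free and nilpotent groups. This property is closed under extensions. Integral group rings of polycyclic groups are Noetherian.

**(F2)** (Tavgen [Ta]; see [G1, §5].) For $g\ge2$ there are primitive $x_1,\dots,x_m\in H$ with $\mathrm{Sp}=\langle t_{x_1}\rangle\cdots\langle t_{x_m}\rangle$, where $t_x$ is the transvection along $x$.

**(F3)** (Johnson [J].) For $g\ge3$, the group $\mathcal I$ is finitely generated and is generated by genus one bounding pair maps. Moreover, $H_1(\mathcal I;\mathbb R)\cong\wedge^3H_{\mathbb R}$ equivariantly. A genus $h$ bounding pair map whose curves have class $x$ maps to $\pm\sum_{i=1}^h x\wedge u_i\wedge v_i$, where the $u_i,v_i$ are symplectic pairs for the handles it cuts off.

**(F4)** (Minahan [Mi].) Let $g\ge2$ and let $x\in H$ be primitive. The full subcomplex of the curve complex of $\Sigma_g$ on the curves of class $x$ has $\nu\ge g-2$.

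**(F5)** (Harer [Ha, Theorem 1.4]; see also [W, §4].) Let $F$ be a compact connected oriented surface of genus $h$, and let $b_0\ne b_1$ be points of $\partial F$. Let $\mathcal A(F)$ be the complex of isotopy classes of nonseparating systems of arcs from $b_0$ to $b_1$. Then $\nu(\mathcal A(F))\ge2h$ if the points lie on different boundary components, and $\nu(\mathcal A(F))\ge2h-1$ otherwise.

**(F6)** (Bieri–Renz [BR, Theorems A and B], in degree zero.) Let $\Lambda$ be a finitely generated group and $M$ a finitely generated $\mathbb Z\Lambda$-module. A *character* is a nonzero homomorphism $\chi:\Lambda\to\mathbb R$. Characters modulo positive scaling form a sphere. Let $\Sigma(\Lambda;M)$ consist of those $[\chi]$ for which $M$ is finitely generated over the monoid ring of $\{\chi\ge0\}$. This set is open. If $\gamma_2\Lambda\le\Lambda_0\le\Lambda$, then $M$ is finitely generated over $\mathbb Z\Lambda_0$ if and only if $\Sigma(\Lambda;M)$ contains every character vanishing on $\Lambda_0$.

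We also use equivariant homology [Br, Chapter VII]. Suppose $\Lambda$ acts on $Z$, and simplex stabilizers fix their simplices pointwise. For a $\Lambda$-module $A$ there is a spectral sequence
$$E^1_{pq}=\bigoplus_{\sigma\in Z_p/\Lambda}H_q(\Lambda_\sigma;A)\ \Longrightarrow\ H^\Lambda_{p+q}(Z;A).\tag{2.1}$$
The map $H_i^\Lambda(Z;A)\to H_i(\Lambda;A)$ is onto for $i\le\nu(Z)$. This gives the following principle.

**(V)** If $\nu(Z)\ge n$ and $H_i(\Lambda_\sigma;A)=0$ for all simplices $\sigma$ and all $i\le n$, then $H_i(\Lambda;A)=0$ for $i\le n$.

Finally, if $Z'\subset Z$ is invariant and $H_i(Z,Z')=0$ for $i\le n$, then $H_i^\Lambda(Z';A)\to H_i^\Lambda(Z;A)$ is onto for $i\le n$.

## 3. Complexes of curves

### Splitting curves

Let $F$ be a compact connected oriented surface of genus $h$, with its boundary components partitioned into nonempty sets $\partial_-$ and $\partial_+$. Put $\epsilon_\pm=1$ if $\partial_\pm$ is a single component, and $\epsilon_\pm=0$ otherwise. Let $\mathcal L(F)$ be the complex of curves that separate $\partial_-$ from $\partial_+$ and are not boundary-parallel. When using this complex, we treat punctures as boundary components.

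Such complexes are studied in [Mi]. We prove the bound we need by comparison with arc complexes, in the spirit of [GKRW].

**Lemma 3.1.** $\nu(\mathcal L(F))\ge d:=h-\epsilon_--\epsilon_+$.

*Proof.* We use downward induction on the Euler characteristic of $F$. We may assume $d\ge0$.

A vertex $a$ cuts $F$ into $U_a\supset\partial_-$ and $V_a\supset\partial_+$. Let $j(a)$ be the genus of $U_a$. Adjacent vertices have different values of $j$. Choose $b_0,b_1\in\partial_+$, on different components if possible. Let $W\subset\mathcal A(F)*\mathcal L(F)$ consist of the simplices whose arcs are disjoint from their curves.

Build $W$ from $\mathcal A(F)$ by adding the curves in order of increasing $j$. The vertex $a$ is attached along $\mathcal L(U_a)*\mathcal A(V_a)$. By induction and (F5), this join has
$$\nu\ge(j(a)-\epsilon_--1)+(2h-2j(a)-\epsilon_+)+1\ge d.$$
Since $\nu(\mathcal A(F))\ge d$, we get $\nu(W)\ge d$.

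It remains to show that $H_i(W,\mathcal L(F))=0$ for $i\le d$. Filter the relative chains by the number of arcs. A $p$-simplex $\sigma$ of $\mathcal A(F)$ contributes $\widetilde H_{i-p-1}(\mathcal L_\sigma)$ in degree $i$, where $\mathcal L_\sigma\subset\mathcal L(F)$ is spanned by the curves disjoint from $\sigma$. So it suffices to prove $\nu(\mathcal L_\sigma)\ge d-p$.

Cut along $\sigma$ to get a connected surface $F'$ of genus $h'$. Let $\partial'_+$ consist of its boundary components outside $\partial_-$. Each cut lowers the genus by at most one, and the first does not lower it when $\epsilon_+=0$. Hence $h'-\epsilon_-\ge d-p$. There are three cases.

* If $\partial'_+$ has several components, then $\mathcal L_\sigma=\mathcal L(F')$, and induction applies.
* If $\partial'_+$ has one component and $F'$ is not an annulus, then $\mathcal L_\sigma$ is a cone whose apex is the curve parallel to $\partial'_+$.
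* If $F'$ is an annulus, then $d-p\le-1$ and there is nothing to prove. ∎

### Homologous curves on a punctured surface

Let $g\ge2$. Let $S^\circ$ be $S$ with a puncture $o$ in a collar of $\partial S$. The Birman exact sequence splits, so the mapping class group of $S^\circ$ is
$$\mathrm{Mod}^\circ=\pi\rtimes\mathrm{Mod},$$
with $\mathrm{Mod}$ supported off the collar [MP, §3.1]. Write $H_1(S^\circ)=H\oplus\mathbb Ze$, where $e$ is a loop around $o$. The group $\mathrm{Mod}$ preserves this decomposition and fixes $e$. An element of $\pi$ of class $w$ acts by $v\mapsto v\pm\langle w,v\rangle e$.

Fix a primitive $x\in H$. Let $X$ and $Y$ be the complexes of oriented curves in $S$ and $S^\circ$, respectively, whose class in $H$ is $x$. Forgetting $o$, and then capping $\partial S$, gives simplicial maps from $Y$ to $X$ and from $X$ to the complex in (F4). Their point fibres are trees [KLS, §7], so both maps are homotopy equivalences. Thus
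$$\nu(X)=\nu(Y)\ge g-2.\tag{3.1}$$

Consider a $p$-simplex of $X$ or $Y$. Its curves span a rank one subgroup of $H$ and none separates, so its dual graph is a cycle. Label the curves $a_0,\dots,a_p$ and the complementary *pieces* $P_0,\dots,P_p$ so that $\partial S\subset P_0$, and $P_i$ lies to the left of $a_{i-1}$ and to the right of $a_i$ (indices modulo $p+1$). A piece containing neither $o$ nor $\partial S$ has positive genus.

This labelling is canonical. Hence a mapping class that fixes $x$ and preserves the simplex fixes each $a_i$, and commutes with each Dehn twist $T_{a_i}$.

A vertex of $Y$ has *height* $n$ if its class in $H_1(S^\circ)$ is $x+ne$. Choose the sign of $e$ so that, for $1\le i\le p$, the height increases by one from $a_{i-1}$ to $a_i$ if $o\in P_i$. Otherwise it does not change. Let $Y_n$ be the full subcomplex on the vertices of height $n$.

**Proposition 3.2.** *For every $n$, we have $H_i(Y,Y_n)=0$ for $i\le g-1$.*

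*Proof.* Let $Y_{[r,s]}$ be spanned by the vertices with heights in $[r,s]$. We show that $H_i(Y_{[r,s+1]},Y_{[r,s]})=0$ for $i<g$. Replacing $x$ by $-x$ gives the same statement for lowering $r$, and the proposition follows by taking the union.

The relative chain complex has a basis of simplices $\rho\cup\tau$. Here $\tau=\{a_0,\dots,a_p\}$ is a nonempty simplex of $Y_{s+1}$, and $\rho$ is a possibly empty simplex of $Y_s$. Since $\tau$ has constant height, its piece $P=P_0$ contains both $\partial S$ and $o$. The height $s$ curves disjoint from $\tau$ are exactly the curves of $P$ separating $\{a_p,\partial S\}$ from $\{o,a_0\}$. (If $p=0$, then $a_p$ and $a_0$ denote the two sides of the curve.) They span $\mathcal L(P)$, which has $\nu\ge h$ by Lemma 3.1, where $h$ is the genus of $P$.

Deleting a curve of $\tau$ either preserves $P$ or increases its genus. We can therefore filter the relative chains by $h$. The associated graded complex is a direct sum over the possible $P$.

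If $h=g-1$, then $\tau$ is a single curve. The summand is the reduced chain complex of $\mathcal L(P)$, shifted up by one. Its homology vanishes below degree $g$.

If $h<g-1$, the complement $P'$ of $P$ has genus $g-1-h$ and boundary $a_0\cup a_p$. The other curves of $\tau$ form an arbitrary, possibly empty, simplex of $\mathcal L(P')$. The summand is the reduced chain complex of $\mathcal L(P)*\mathcal L(P')$, shifted up by two. Its homology vanishes below degree $h+(g-3-h)+1+2=g$. ∎

## 4. Finite generation over a nilpotent group ring

Fix $r\ge c\ge1$. Assume that $g\ge3$, or that $g=2$ and $r=c=1$. Put
$$N=\pi/\gamma_{c+1}\pi,\qquad K=\gamma_r\mathcal I,\qquad K^\circ=\gamma_{c+1}\pi\rtimes K,\qquad B_k=H_k(K;\mathcal C_c).$$
Since the Johnson filtration is a central series, $K$ acts trivially on $N$. So $K^\circ$ is normal in $\mathrm{Mod}^\circ$. Put
$$\Gamma=\mathrm{Mod}^\circ/K^\circ=N\rtimes(\mathrm{Mod}/K),\qquad Q=N\rtimes(\mathcal I/K),\qquad R=\mathbb ZQ.$$
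Then $\Gamma/Q=\mathrm{Sp}$. The group $Q$ is finitely generated. It is nilpotent because $\mathcal I$ acts trivially on the lower central quotients of $N$.

The group $\gamma_{c+1}\pi$ is free and $K^\circ\to K$ splits. The Hochschild–Serre spectral sequence therefore gives exact sequences of $\Gamma$-modules
$$0\to B_{n-1}\to H_n(K^\circ)\to H_n(K)\to0.\tag{4.1}$$

Choose free resolutions of $\mathbb Z$ of finite type, $\mathbf F$ over $\mathrm{Mod}^\circ$ and $\overline{\mathbf F}$ over $N\rtimes\mathrm{Mod}$, together with an equivariant comparison map $\mathbf F\to\overline{\mathbf F}$. Taking coinvariants, define
$$\overline D=\overline{\mathbf F}_K,\qquad D=\mathrm{cone}\big(\mathbf F_{K^\circ}\to\overline{\mathbf F}_K\big).$$
These are complexes of finitely generated free $\mathbb Z\Gamma$-modules. By (4.1),
$$H_n(\overline D)=H_n(K),\qquad H_n(D)=B_{n-2}.\tag{4.2}$$

**Lemma 4.1.** *The map $H_n^{K^\circ}(Y)\to H_n(K^\circ)$ is onto for $n\le g-2$. Its image contains $B_{n-1}$ for $n\le g-1$.*

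*Proof.* The first assertion follows from (3.1). For $n=g-1$, the long exact sequence of the augmentation $C_*(Y)\to\mathbb Z$, together with (3.1), identifies the image with the kernel of a natural map
$$H_{g-1}(K^\circ)\to H_0\big(K^\circ;\widetilde H_{g-2}(Y)\big).$$
The map $Y\to X$ is an equivariant homotopy equivalence and $K^\circ\to K$ is onto. So the target maps isomorphically to $H_0(K;\widetilde H_{g-2}(X))$. By naturality the displayed map factors through $H_{g-1}(K)$, and hence kills $B_{g-2}$. ∎

**Proposition 4.2.** *For $k\le g-2$, the modules $H_k(K)$ and $B_k$ are finitely generated over $R$.*

*Proof.* Let $\Gamma_x\le\Gamma$ be the preimage of $\langle t_x\rangle$. It is polycyclic. Call a $\Gamma_x$-module *$x$-finite* if each of its finitely generated $\mathbb Z\Gamma_x$-submodules is finitely generated over $R$. Since $R$ and $\mathbb Z\Gamma_x$ are Noetherian, this property passes to sums, subquotients and extensions.

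*Step 1: both modules are $x$-finite for every primitive $x$.* The preimage of $\Gamma_x$ in $\mathrm{Mod}^\circ$ acts on $Y$. So $\Gamma_x$ acts on the spectral sequence (2.1) for the action of $K^\circ$ on $Y$.

Let $v$ lie in the summand $H_q(K^\circ_\sigma)$, and let $a$ be a vertex of $\sigma$. The twist $T_a$ fixes $\sigma$ and centralizes $K^\circ_\sigma$, so it fixes $v$. Since $\Gamma_x=Q\langle T_a\rangle$, we have $\mathbb Z\Gamma_xv=Rv$. Thus the $E^1$ page is $x$-finite, and so is each $H_n^{K^\circ}(Y)$. Now apply Lemma 4.1 and (4.1).

*Step 2: a finitely generated $\mathbb Z\Gamma$-module that is $x$-finite for all primitive $x$ is finitely generated over $R$.* By (F2), $\Gamma=\Gamma_{x_1}\cdots\Gamma_{x_m}$. Start with a finite generating set, and take successively its span under $\Gamma_{x_m},\dots,\Gamma_{x_1}$. Each span is finitely generated over $R$, and the last is the whole module.

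*Step 3: a $\Gamma$-module $M$ that is finitely generated over $R$ is of type $FP_\infty$ over $\mathbb Z\Gamma$.* It is $FP_\infty$ over the Noetherian ring $R$. Hence $\mathbb Z[\mathrm{Sp}]\otimes M\cong\mathrm{Ind}_Q^\Gamma M$ is $FP_\infty$ over $\mathbb Z\Gamma$. Tensoring $M$ with a finite type free $\mathbb Z[\mathrm{Sp}]$-resolution of $\mathbb Z$ gives a resolution of $M$ by $FP_\infty$ modules, which proves the claim.

*Step 4: induction on the degree.* Let $C$ be $D$ or $\overline D$. Suppose that $H_i(C)$ is finitely generated over $R$ for $i<n$. By Step 3 these modules are $FP_\infty$ over $\mathbb Z\Gamma$. Write $Z_i$ for the cycles of $C$, and consider the exact sequences
$$0\to\partial C_{i+1}\to Z_i\to H_i(C)\to0,\qquad 0\to Z_{i+1}\to C_{i+1}\to\partial C_{i+1}\to0.$$
If two terms of a short exact sequence are $FP_\infty$, so is the third. Hence $Z_0,\dots,Z_n$ are $FP_\infty$, and $H_n(C)$ is finitely generated over $\mathbb Z\Gamma$. In the stated range, Steps 1 and 2 and (4.2) show that it is finitely generated over $R$. ∎

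## 5. Proof of Theorem B

Take $r=c=1$. Then $K=\mathcal I$, $R=\mathbb Z[H]$, and $\Gamma=H\rtimes\mathrm{Sp}$ acts faithfully on $H_1(S^\circ)$. Hence $K^\circ$ preserves each $Y_n$, and the twists about the vertices of $Y_n$ all have the same image $\tau_n\in\Gamma$.

Let $k\le g-2$. As in Step 1 above, $\tau_n$ acts trivially on the $E^1$ page of (2.1) for the action of $K^\circ$ on $Y_n$. So $(\tau_n-1)^{k+2}$ kills $H_{k+1}^{K^\circ}(Y_n)$. By Proposition 3.2 this group surjects onto $H_{k+1}^{K^\circ}(Y)$. Lemma 4.1 then gives
$$(\tau_n-1)^{k+2}B_k=0.\tag{5.1}$$

The elements $\tau_0$ and $\tau_1$ are represented by twists about the two boundary curves of a punctured annulus. They commute, and $\tau_1\tau_0^{-1}$ is $\pm x\in H$. So every primitive element of $H$ acts unipotently on $B_k$. Applying this to a basis of $H$, we see that $R$ acts through a quotient ring that is finitely generated as an abelian group. By Proposition 4.2, $B_k=H_k(\mathcal I;\mathcal C_1)$ is a finitely generated abelian group. The assertion for $\mathrm{Mod}$ follows from the Hochschild–Serre spectral sequence, because $\mathrm{Sp}$ is $FP_\infty$.

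For algebraicity we argue as in [G1]. By [BMS, Theorem 16.2], the representation $\rho$ of $\mathrm{Sp}$ on $B_k\otimes\mathbb Q$ agrees with an algebraic representation $\rho'$ on a finite index subgroup. Since $\tau_0=t_x^{\pm1}$, the operator $\rho(t_x)$ is unipotent by (5.1). So is $\rho'(t_x)$. Their $m$th powers agree for some $m>0$, so they are equal. Transvections generate $\mathrm{Sp}$, so $\rho=\rho'$.

For sharpness, let $g=2$ and suppose that $B_1\otimes\mathbb Q$ is finite-dimensional. We have just shown that $B_0$ is finitely generated. Hence $H_1(H\times\mathcal I;\mathcal C_1\otimes\mathbb Q)$ is finite-dimensional. But it surjects onto
$$H_1\big(\mathcal I;(\mathcal C_1)_H\otimes\mathbb Q\big)=H_1(\mathcal I;\mathbb Q)\otimes\wedge^2H.$$
This is infinite-dimensional, because $\mathcal I$ surjects onto the closed genus two Torelli group, which is free of infinite rank [Me]. This is a contradiction. For $g=1$, the group $\mathcal I\cong\mathbb Z$ acts trivially on $\mathcal C_1\cong\mathbb Z[H]$, so $H_1(\mathcal I;\mathcal C_1)\cong\mathbb Z[H]$. ∎

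## 6. Vanishing of Novikov homology

Let $g\ge3$, and keep the notation of Section 4. Put $G=\pi\rtimes\mathcal I$. We regard characters of $Q$ as characters of $G$. By (F3),
$$H_1(G;\mathbb R)=H_{\mathbb R}\oplus\wedge^3H_{\mathbb R},\tag{6.1}$$
and $\mathrm{Mod}^\circ$ acts on this space through an algebraic representation of $\mathrm{Sp}$. Call a character *generic* if its kernel in $G$ is normal in $\mathrm{Mod}^\circ$.

**Lemma 6.1.** *Every nonempty closed $\mathrm{Sp}$-invariant subset of the character sphere of $Q$ contains a generic character.*

*Proof.* Pass to a minimal such subset $\Omega$. For $z\in G$, let $\Omega_z=\{[\chi]\in\Omega:\chi(z)=0\}$.

Suppose $\Omega_z$ has nonempty interior in $\Omega$. By minimality and compactness, there are finitely many $\mathrm{Mod}^\circ$-conjugates $z_i$ of $z$ with $\Omega=\bigcup_i\Omega_{z_i}$. For $[\chi]\in\Omega$, the product of the polynomial functions $f\mapsto\chi(f\cdot[z_i])$ vanishes on $\mathrm{Sp}$. This group is Zariski dense in the irreducible variety $\mathrm{Sp}_{2g}$, so one factor vanishes identically. In particular $\chi(z)=0$. Thus $\Omega_z=\Omega$.

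By Baire's theorem, some $[\chi]\in\Omega$ avoids all the nowhere dense sets $\Omega_z$. Its kernel is $\{z:\Omega_z=\Omega\}$, which is normal in $\mathrm{Mod}^\circ$. ∎

An edge $\{a_0,a_1\}$ of $Y$ has *type* $(h,\varepsilon)$ if its piece $P_1$ has genus $h$ and contains $\varepsilon\in\{0,1\}$ punctures. The possible types are $(h,0)$ with $1\le h\le g-1$, and $(h,1)$ with $0\le h\le g-1$. The elements $T_{a_0}T_{a_1}^{-1}\in G$ of a given type are conjugate in $\mathrm{Mod}^\circ$. A generic $\chi$ therefore vanishes on all of them or on none. In the second case we call the type *live*.

**Lemma 6.2.** *Let $\chi$ be generic.*

*(a) If $\chi|_{\mathcal I}\ne0$, then the types $(h,0)$ with $1\le h\le g-2$ are live.*

*(b) If $\chi|_\pi\ne0$, then all types $(h,0)$ are live, or all types $(h,1)$ are live.*

*Proof.* Take a symplectic basis $x,y,u_1,v_1,\dots,u_{g-1},v_{g-1}$, and put $w_i=x\wedge u_i\wedge v_i$. By (F3) and the action on $H_1(S^\circ)$, a suitable element of type $(h,\varepsilon)$ has class $\pm(\pm\varepsilon x,\ w_1+\dots+w_h)$ in (6.1). If this type is not live, permuting the handles gives
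$$\chi\Big(\pm\varepsilon x,\ \sum_{i\in J}w_i\Big)=0\quad\text{whenever }|J|=h,\tag{6.2}$$
with a sign independent of $J$.

(a) If $\varepsilon=0$ and $1\le h\le g-2$, then (6.2) forces $\chi(0,w_i)=0$ for every $i$. By genericity, $\chi$ kills all genus one bounding pair maps. Hence $\chi|_{\mathcal I}=0$.

(b) Suppose that neither $(h,0)$ nor $(h',1)$ is live. Averaging (6.2) over $J$ for the first type gives $\chi(0,\sum_iw_i)=0$. Averaging for the second then gives $\chi(x,0)=0$. By genericity, $\chi|_\pi=0$. ∎

Call a module $A$ over a subgroup of $G$ *$\chi$-local* if $1-z$ is bijective on $A$ for every $z$ in that subgroup with $\chi(z)\ne0$. Central elements act trivially on group homology, so we have:

**(Z)** If $A$ is a $\chi$-local $\Lambda$-module and $\chi$ is nonzero on the centre of $\Lambda$, then $H_*(\Lambda;A)=0$.

**Proposition 6.3.** *Let $\chi$ be generic.*

*(a) If $\chi|_{\mathcal I}\ne0$ and $A$ is a $\chi$-local $\mathcal I$-module, then $H_i(\mathcal I;A)=0$ for $i\le g-3$.*

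*(b) If $\chi|_\pi\ne0$ and $A$ is a $\chi$-local $G$-module, then $H_i(G;A)=0$ for $i\le g-2$.*

*Proof.* (a) By (V) and (3.1), it suffices to show that $H_i(\mathcal I_\sigma;A)=0$ for $i\le g-3$ and every simplex $\sigma$ of $X$.

Call a simplex *good* if it contains a bounding pair of genus between $1$ and $g-2$. For a good simplex, all this homology vanishes by Lemma 6.2(a) and (Z). Every simplex of dimension at least two is good. For each remaining $\sigma$, we find an $\mathcal I_\sigma$-invariant subcomplex $Z$ of its link such that $\nu(Z)\ge g-3$ and $\sigma\cup\{b\}$ is good for each vertex $b$ of $Z$. Applying (V) to $Z$ then finishes the proof.

If $\sigma$ is an edge whose piece $P_1$ has genus $g-1$, take $Z=\mathcal L(P_1)$ and use Lemma 3.1.

If $\sigma$ is a vertex $a$, let $F$ be $S$ cut along $a$, with $\partial_-$ one copy of $a$. Then $\nu(\mathcal L(F))\ge g-2$. Obtain $Z$ by deleting the vertices $b$ with $j(b)=g-1$. These are pairwise nonadjacent, and their links $\mathcal L(U_b)$ have $\nu\ge g-3$. So $H_i(\mathcal L(F),Z)=0$ for $i<g-2$, which gives $\nu(Z)\ge g-3$.

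(b) We use the two alternatives of Lemma 6.2(b).

*Suppose all types $(h,0)$ are live.* Let $\sigma$ be a simplex of $Y$. If some piece contains neither $o$ nor $\partial S$, then $H_*(G_\sigma;A)=0$ by (Z).

Otherwise there are one or two pieces $P_i$, of total genus $g-1$. In each, take $\partial_-$ to be the left side of $a_{i-1}$. Then $\partial_+$ has at least two components, counting the puncture. By Lemma 3.1, the join of the complexes $\mathcal L(P_i)$ has $\nu\ge g-2$. Each of its vertices forms an edge of some type $(h,0)$ with a vertex of $\sigma$. By (Z) and (V), $H_i(G_\sigma;A)=0$ for $i\le g-2$. Now apply (V) to $Y$.

*Suppose all types $(h,1)$ are live.* The group $G$ acts on heights by translations. Let $G_0\trianglelefteq G$ be the kernel of this action. A simplex of nonconstant height contains an edge of some type $(h,1)$. The corresponding element $T_aT_b^{-1}$ lies in $G_0$ and is central in the stabilizer of the simplex. By (Z) and (2.1),
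$$\bigoplus_{n\in\mathbb Z}H_i^{G_0}(Y_n;A)\xrightarrow{\ \cong\ }H_i^{G_0}(Y;A).$$
For $i\le g-1$, Proposition 3.2 says that each single summand surjects onto the right side. Since there is more than one summand, they all vanish. By (3.1), $H_i(G_0;A)=0$ for $i\le g-2$. The Hochschild–Serre spectral sequence gives the same for $G$. ∎

For a character $\chi$ of $Q$, the *Novikov ring* $\widehat R=\widehat R_\chi$ consists of the formal sums $\sum_{q\in Q}n_qq$ having finitely many nonzero terms with $\chi(q)\le s$, for each $s\in\mathbb R$. By the geometric series, it is a $\chi$-local right $G$-module.

**Lemma 6.4.** *Let $\Lambda\le Q$ satisfy $\chi|_\Lambda\ne0$, and let $M$ be a $\Lambda$-module that is finitely generated over $\mathbb Z$. Then $\mathrm{Tor}_*^{\mathbb Z\Lambda}(\widehat R,M)=0$.*

*Proof.* Since $\widehat R$ is torsion-free, these groups are $H_*(\Lambda;\widehat R\otimes M)$, with the diagonal action. The module $\widehat R\otimes M$ consists of the Novikov sums with coefficients in $M$. Choose $z\in\Lambda$ with $\chi(z)>0$. The geometric series inverts $1-z$ on this module, so $H_*(\langle z\rangle;\widehat R\otimes M)=0$. Every subgroup of a nilpotent group is subnormal, so repeated use of the Hochschild–Serre spectral sequence proves the lemma. ∎

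**Proposition 6.5.** *If $\chi$ is generic, then*
$$H_n(\widehat R\otimes_R\overline D)=0\ \text{ for }n\le g-3,\qquad H_n(\widehat R\otimes_RD)=0\ \text{ for }n\le g-1.$$

*Proof.* Put $\overline G=N\rtimes\mathcal I$. The first complex computes $H_*(\overline G;\widehat R)$. The second computes the relative homology of $G\to\overline G$ with coefficients in $\widehat R$.

Suppose $\chi|_\pi\ne0$. Lemma 6.4 gives $H_*(N;\widehat R)=0$, so $H_*(\overline G;\widehat R)=0$. Hence $H_n(\widehat R\otimes_RD)=H_{n-1}(G;\widehat R)$, and Proposition 6.3(b) applies.

Suppose $\chi|_\pi=0$, so that $\chi|_{\mathcal I}\ne0$. We claim that $H_q(\Lambda;\widehat R)$ is a $\chi$-local $\mathcal I$-module for $\Lambda=\pi$ and $\Lambda=N$. Compute it with a finite type free $\mathbb Z\Lambda$-resolution. An element $z\in\mathcal I$ acts through a chain map. In each degree this is right multiplication by a matrix $z\Theta$, where $\Theta$ has entries in $\mathbb ZN$. If $\chi(z)>0$, the series $\sum_{m\geq0}(z\Theta)^m$ converges, so $1-z$ is bijective on homology. If $\chi(z)<0$, apply this to $z^{-1}$. This proves the claim.

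By the five lemma, the relative homology groups $A_q$ of $\pi\to N$ with coefficients in $\widehat R$ are also $\chi$-local. Since $\pi\to N$ is onto, $A_0=A_1=0$. Now apply Proposition 6.3(a) to the absolute and relative Hochschild–Serre spectral sequences
$$H_p(\mathcal I;H_q(N;\widehat R))\Rightarrow H_{p+q}(\widehat R\otimes_R\overline D),\qquad H_p(\mathcal I;A_q)\Rightarrow H_{p+q}(\widehat R\otimes_RD).$$
The terms of both vanish for $p\le g-3$, and those of the second also vanish for $q\le1$. ∎

## 7. Proofs of Theorem A and Corollary C

The next lemma is the reason that the range does not depend on $c$ or $r$.

**Lemma 7.1.** *Let $Q$ be a finitely generated nilpotent group. A $\mathbb ZQ$-module $M$ that is finitely generated over $\mathbb Z[\gamma_2Q]$ is finitely generated over $\mathbb Z$.*

*Proof.* Let $j\ge2$, and suppose that $m_1,\dots,m_b$ generate $M$ over the group ring of $\Lambda=\gamma_jQ$. We show that $M$ is finitely generated over $\mathbb Z[\gamma_{j+1}Q]$; the lemma follows by induction. By (F6), it suffices to show that $[\psi]\in\Sigma(\Lambda;M)$ for each character $\psi$ of $\Lambda$ vanishing on $\gamma_{j+1}Q$. Such a $\psi$ is invariant under conjugation by $Q$.

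Let $M_s$ be the additive span of the elements $lm_i$ with $l\in\Lambda$ and $\psi(l)\ge s$. Put
$$v(m)=\sup\{s:m\in M_s\}\in\mathbb R\cup\{\infty\}.$$
Then $v(lm)=v(m)+\psi(l)$ for $l\in\Lambda$.

Given $q\in Q$, choose $C_q$ such that $q^{\pm1}m_i\in M_{-C_q}$ for all $i$. The identity $qlm_i=(qlq^{-1})qm_i$ and the invariance of $\psi$ give $q^{\pm1}M_s\subset M_{s-C_q}$. Hence, if $v(m)$ is finite, so is $v(qm)$, and $|v(qm)-v(m)|\le C_q$.

Suppose $v(m)<\infty$ for some $m$. Nilpotent groups are amenable, so there is a left-invariant mean $\mu$ on $Q$. Define
$$\phi(q)=\mu\big(p\mapsto v(qpm)-v(pm)\big).$$
Invariance of $\mu$ gives $\phi(qq')=\phi(q)+\phi(q')$, and $\phi|_\Lambda=\psi$. This is impossible, since $\Lambda\le[Q,Q]$ and $\psi\ne0$.

So $v\equiv\infty$ and $M=M_0$. This means that $[\psi]\in\Sigma(\Lambda;M)$. ∎

**Proof of Theorem A.** Choose $r\ge c$ with $K=\gamma_r\mathcal I\le L$. Let $(C,n_0)$ be $(\overline D,g-3)$ or $(D,g-1)$. We prove by induction on $n\le n_0$ that $M=H_n(C)$ is finitely generated over $\mathbb Z$. By Proposition 4.2, it has finitely many generators $m_1,\dots,m_b$ over $R$.

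Let $\chi$ be generic, and consider the spectral sequence
$$\mathrm{Tor}_p^R(\widehat R,H_q(C))\Rightarrow H_{p+q}(\widehat R\otimes_RC).$$
The rows $q<n$ vanish, by induction and Lemma 6.4. So Proposition 6.5 gives $\widehat R\otimes_RM=0$.

Thus each basis vector of $\widehat R^b$ is a finite $\widehat R$-linear combination of relations among the $m_i$. Truncating the coefficients at a sufficiently high level gives equations
$$m_i=\sum_jr_{ij}m_j,$$
with each $r_{ij}\in R$ supported in $\{\chi\ge1\}$. Iterating these equations expresses any $qm_i$, for $q\in Q$, as a combination of the $m_j$ with coefficients supported in $\{\chi\ge0\}$. Hence $[\chi]\in\Sigma(Q;M)$.

The complement of $\Sigma(Q;M)$ is closed. It is $\mathrm{Sp}$-invariant because $M$ is a $\Gamma$-module. It contains no generic character, so it is empty by Lemma 6.1. By (F6), $M$ is finitely generated over $\mathbb Z[\gamma_2Q]$. By Lemma 7.1, it is finitely generated over $\mathbb Z$. This completes the induction.

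By (4.2), $H_k(K)$ and $H_k(K;\mathcal C_c)$ are finitely generated for $k\le g-3$. The group $L/K$ is $FP_\infty$, since its map to $\mathrm{Sp}$ has $FP_\infty$ image and finitely generated nilpotent kernel. The Hochschild–Serre spectral sequence now gives the result for $L$.

For the other two surfaces we use a descent principle. Suppose that every row of the $E^2$ page of a Hochschild–Serre spectral sequence is a finite direct sum of copies of the bottom row. If the abutment is finitely generated in degrees at most $k$, then induction on $p$ shows that $E^2_{p,0}$ is finitely generated for $p\le k$.

The kernel of $\mathcal I\to\mathcal I_{g,1}$ is a central $\mathbb Z$. The kernel of $\mathcal I_{g,1}\to\mathcal I_g$ is $\pi_1(\Sigma_g)$, whose homology is free of finite rank with trivial action. The preimages in $\mathcal I$ of $\gamma_r\mathcal I_{g,1}$ and $\gamma_r\mathcal I_g$ contain $\gamma_r\mathcal I$. Applying descent once or twice therefore proves finite generation of $H_k$ for $\gamma_r\mathcal I_{g,1}$ and $\gamma_r\mathcal I_g$. General $L$ follows as before. ∎

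**Proof of Corollary C.** The boundary twist acts on $\pi$ as conjugation by an element of $\gamma_2\pi$, so it acts trivially on $\mathcal C_1$. By Theorem B and descent, $H_k(\mathcal I_{g,1};\mathcal C_1)$ and $H_k(\mathrm{Mod}_{g,1};\mathcal C_1)$ are finitely generated for $k\le g-2$.

Capping the boundary circles of the universal abelian cover gives an exact sequence of $\mathrm{Mod}_{g,1}$-modules, as in [MP, §2.3]:
$$0\to\mathbb Z[H]\to\mathcal C_1\to\overline{\mathcal C}\to0.$$
The required map is the connecting homomorphism, and the bounds on its kernel and cokernel follow from the long exact sequence.

For $k=1$ and $g\ge2$, the connecting maps for $\mathcal I_{g,1}$ and $\mathrm{Mod}_{g,1}$ have finitely generated cokernels. Their targets are $\mathbb Z[H]$ and $\mathbb Z[H]_{\mathrm{Sp}}$. Both have infinite rank, since $\mathrm{Sp}$ has infinitely many orbits on $H$. ∎

## 8. Proof of Theorem D

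Let $j\ge2$, and suppose that $U=\gamma_j\Lambda$ is finitely generated. Fix a Cayley graph of $U$. Let $\psi$ be a character of $U$ vanishing on $\gamma_{j+1}\Lambda$, so that $\psi$ is invariant under conjugation by $\Lambda$. By the Bieri–Neumann–Strebel criterion ([BNS, Theorem B1]; see [St] for this formulation), $\gamma_{j+1}\Lambda$ is finitely generated provided that, for every such $\psi$, the set $\{\psi\ge0\}$ spans a connected subgraph.

For $l\in U$, let $u(l)$ be the supremum, over edge paths from $1$ to $l$, of the minimum of $\psi$ on the vertices of the path. Put
$$\delta(l)=\min(0,\psi(l))-u(l)\ge0.$$
If $\delta$ is bounded, any two sufficiently high vertices are joined inside $\{\psi\ge0\}$. Any vertex can be moved upward along a generator, so this subgraph is connected. Assume, for a contradiction, that $\delta$ is unbounded.

Conjugation by $f\in\Lambda$ preserves $\psi$ and is bi-Lipschitz on $U$. Hence the function
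$$\beta_f(l)=u(flf^{-1})-u(l)$$
is bounded. These functions satisfy $\beta_{ff'}=\beta_f\circ f'+\beta_{f'}$, where $f'$ acts by conjugation.

If $f\in U$, then $\beta_f(l)=\psi(f)$ whenever $\delta(l)$ is large enough. Indeed, the supremum for paths from $f$ to $fl$ is $\psi(f)+u(l)$. The endpoints $f$ and $fl$ are joined to $1$ and $flf^{-1}$ by paths of fixed length. For large $\delta(l)$, these two paths stay strictly above the level $\psi(f)+u(l)$. So changing the endpoints does not change the supremum.

Let $\mathcal B$ be the quotient of $\ell^\infty(U)$ by the functions tending to zero as $\delta\to\infty$. It is a nonzero unital commutative $C^*$-algebra. The group $\Lambda$ acts on it, because each conjugation changes $\delta$ by a bounded amount. In $\mathcal B$ we have $\beta_n=\psi(n)$ for $n\in U$. Applying the cocycle identity to $fn=(fnf^{-1})f$ shows that every $\beta_f$ lies in the fixed subalgebra $\mathcal B^U$.

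The amenable group $\Lambda/U$ fixes a state $\mu$ on $\mathcal B^U$. Then $f\mapsto\mu(\beta_f)$ is a homomorphism $\Lambda\to\mathbb R$ extending $\psi$. This contradicts $U\le[\Lambda,\Lambda]$, and the first assertion follows by induction on $j$.

For $g\ge4$, the group $\gamma_2\mathcal I$ is finitely generated [CEP, Theorem A]. Hence so is every $\gamma_r\mathcal I$. Since $\mathcal I/\gamma_r\mathcal I$ is finitely generated and nilpotent, every subgroup between $\gamma_r\mathcal I$ and $\mathcal I$ is finitely generated as well. This includes the terms of the Johnson filtration. ∎
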